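# A Dichotomy for Fisher Markets: From Covering Constraints to All Convex Preferences

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine which families of preferences allow approximate equilibria of Fisher markets to be computed efficiently. To each utility function we attach a closed, possibly empty, subinterval of $[1,\infty]$: the set of $r$ for which its matrix of price effects is accretive in the $\ell_r$ norm. If the intervals of a family have a common point, there is a fully polynomial approximation scheme. If they do not, the problem is PPAD-hard, and two members of the family already witness this.

Gross substitutes fall under $r=1$, and the law of demand is $r=2$. Every $r$ gives a different maximal tractable class. Piecewise-linear preferences, which include those defined by covering constraints, are tractable exactly when they are homothetic up to satiation.

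## 1 Introduction

Competitive equilibrium is an attractive rule for sharing resources among agents with budgets. The allocation is efficient, and with equal budgets no agent envies another. When a computer runs the market, as it does for machine time or bandwidth, these benefits are available only if an equilibrium can be found. A designer choosing a language in which agents describe their needs must therefore ask which languages lead to a tractable problem.

For Fisher markets the known answers form a list. There are polynomial time algorithms for homothetic utilities [9, 12], for gross substitutes [5], and for demand that obeys the law of demand [6]. Separable piecewise-linear concave utilities are PPAD-hard [4, 17]. Devanur, Garg, Mehta, Vazirani and Yazdanbod [8] introduced agents who minimize delay subject to covering constraints. They report a PPAD-hardness proof by Rubinstein for that model, and they give a polynomial time algorithm for a subclass whose equilibria can form a non-convex set.

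These results do not say where the boundary lies. Chen, Paparas and Yannakakis [3] asked for a property of families of utility functions such that the problem is polynomial when the property holds and hard when it fails. They proved a sufficient condition for hardness in exchange markets, using auxiliary linear traders.

We answer their question for Fisher markets. The answer is a continuum of conditions, one for each $r\in[1,\infty]$. Think of a small relative change $v$ in the price of a good with market value $P$ as a signal of strength $P|v|^r$. A family is tractable when, for one fixed $r$, none of its agents can amplify such signals. Different values of $r$ are incompatible. For example, $\min(x_1,x_2)$ and $x_1\min(x_2,\frac12)$ each define a tractable family, but markets containing both are PPAD-hard.

The main difficulty is to prove hardness from a purely local failure, without knowing how the agents behave at other prices. Pólya's theorem on positive polynomials lets us combine the failures for different $r$ into one unstable market. We then damp this market until it is exactly on the verge of instability. This gives a good whose price we control globally but which is extremely sensitive to small disturbances. Such goods can be wired into circuits.

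The classification concerns approximate equilibria, with running time polynomial in $1/\epsilon$. It concerns restrictions on the individual agents. Joint restrictions on a whole market, such as the extensibility condition of [8], are outside its scope.

**Organization.** Section 2 defines the model and states the results. Section 3 gives the algorithm, Section 4 the reduction, and Section 5 examples. The appendices contain related work (A), the proofs omitted from Sections 2 and 4 (B and C), and the piecewise-linear case (D).

## 2 Model and Main Results

A *utility function* of arity $k$ is a continuous, quasi-concave, nondecreasing, non-constant function $u:\mathbb R_+^k\to\mathbb R$ such that $u(x+\delta\mathbf 1)>u(x)$ for all $\delta>0$, unless $x$ maximizes $u$. Every continuous, concave, nondecreasing, non-constant function qualifies. Satiation is allowed.

For prices $p>0$, let $V(p,w)$ be the largest utility affordable with income $w$. The *demand* $D(p)$ is the set of cheapest bundles with utility $V(p,1)$. Thus a satiated agent keeps her change, as in the thrifty equilibria of [2]. These bundles cost
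$$E(p)=\min\{1,\Gamma(p)\},$$
where $\Gamma(p)$ is the least cost of a maximizer of $u$, or $\infty$ if there is none. Since $V$ and $E$ are continuous, $D$ has a closed graph. Its values are nonempty and convex.

Following [3], a *family* $\mathcal U$ is a set of utility functions, named by binary strings, that contains the *single-minded* function $u(x)=x$. A *market over $\mathcal U$* has $m$ goods with supplies $c_j>0$, and $n$ agents. Agent $i$ has a budget $B_i>0$, a list $j_1,\dots,j_k$ of distinct goods, and utility
$$u_i(x)=u(x_{j_1}/a_1,\dots,x_{j_k}/a_k)$$
for some $u\in\mathcal U$ and units $a_l>0$. All numbers are rational. Her bundles contain only listed goods. Let $V_i(p,w)$ be her best affordable utility, and $E_i(p)$ the cost of her cheapest optimal bundle at budget $B_i$.

**Definition 1 (Approximate equilibrium).** Prices $p>0$ and bundles $x_i$ form an *$\epsilon$-equilibrium* if:

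1. $u_i(x_i)\ge V_i(p,(1-\epsilon)B_i)$ and $p\cdot x_i\le E_i(p)+\epsilon B_i$ for every agent $i$;
2. $\sum_i x_{ij}\le(1+\epsilon)c_j$ for every good $j$;
3. $\sum_jp_jc_j\le\sum_ip\cdot x_i+\epsilon\sum_iB_i$.

They form a *tight* $\epsilon$-equilibrium if conditions 1 and 2 hold and $\sum_ix_{ij}\ge(1-\epsilon)c_j$ for every $j$.

### 2.1 Exponents

We use logarithmic prices $y=\log p$. Exponentials, logarithms and the product $\circ$ act coordinatewise. The set of *share vectors* of $u$ is
$$S(y)=\{p\circ x: x\in D(p)\}.$$
On her listed goods, agent $i$ spends $B_i$ times a vector in $S(y+\zeta_i)$, where $e^{\zeta_i}=a/B_i$. Hence the budget and the offset $\zeta_i$ can be chosen independently.

Let $S_\eta(y)$ be the union of the sets $S(y')$ over $\|y'-y\|_\infty\le\eta$. Throughout, $\xi$ denotes a Gaussian vector with distribution $N(0,\rho^2I)$.

**Lemma 1.** For $\rho,\delta\in(0,1]$, $\eta>0$ and every $y$,
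$$\Pr\big[\operatorname{diam}_\infty S_\eta(y+\xi)>\delta\big]=O\big(k^2\eta/(\rho\delta^3)\big).$$
In particular, $S(y)$ is a single vector $s(y)$ for almost every $y$.

For $\rho\in(0,1]$ define the *smoothed shares* and their *matrix of price effects* by
$$\sigma_{u,\rho}(y)=\mathbb E\,s(y+\xi),\qquad M_{u,\rho}(y)=\operatorname{diag}\sigma_{u,\rho}(y)-\nabla\sigma_{u,\rho}(y).$$
Here $\nabla$ of a vector function is its Jacobian.

**Definition 2 (Exponents).** A square matrix $M$ is *$r$-accretive* if the following holds.

- For $1<r<\infty$: $\sum_j\operatorname{sgn}(v_j)|v_j|^{r-1}(Mv)_j\ge0$ for all $v$.
- For $r=1$: $M_{ll}\ge\sum_{j\ne l}|M_{jl}|$ for all $l$.
- For $r=\infty$: $M_{ll}\ge\sum_{j\ne l}|M_{lj}|$ for all $l$.

The set $I(u)$ of *exponents* of $u$ consists of all $r\in[1,\infty]$ such that every $M_{u,\rho}(y)$ is $r$-accretive.

Smoothing serves only to handle jumps in demand. The $r$-accretive matrices form a closed convex cone. So if demand is locally Lipschitz, then $r\in I(u)$ exactly when the matrix
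$$M_{jl}=-p_jp_l\,\partial x_j/\partial p_l$$
is $r$-accretive at almost every $p$. For $r=2$ this is the law of demand. For $r=1$ and $r=\infty$ it is diagonal dominance by columns and by rows.

**Lemma 2.**

(a) $I(u)$ is a closed, possibly empty, interval.

(b) If no $M_{u,\rho}(y)$ has a positive off-diagonal entry, then $1\in I(u)$.

(c) If every $M_{u,\rho}(y)$ is symmetric, then $2\in I(u)$.

### 2.2 Efficient computation

An algorithm needs access to demand. A *demand oracle* takes $u$, rational $p>0$ and $\eta>0$. It returns a rational $\hat x$ with $\hat x\ge x$ and $p\cdot(\hat x-x)\le\eta$, for some $x\in D(\hat p)$ with $\|\log\hat p-\log p\|_\infty\le\eta$. We assume that it runs in time polynomial in its input length and $1/\eta$. For piecewise-linear utilities, linear programming provides such an oracle.

**Theorem 1 (A common exponent implies an FPTAS).** Suppose that $\bigcap_{u\in\mathcal U}I(u)\ne\emptyset$ and that $\mathcal U$ has a demand oracle. Then a randomized algorithm finds an $\epsilon$-equilibrium of any market over $\mathcal U$, with probability at least $2/3$, in time polynomial in the input length and $1/\epsilon$. If the arities are bounded, the algorithm can be made deterministic.

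**Theorem 2 (No common exponent implies hardness).** Suppose that $\bigcap_{u\in\mathcal U}I(u)=\emptyset$. There is $\epsilon_0>0$ such that finding an $(\epsilon_0/n)$-equilibrium of a market over $\mathcal U$ is PPAD-hard, and so is finding a tight $\epsilon_0$-equilibrium. The hard markets have exact equilibria, and they use at most two functions of $\mathcal U$ besides the single-minded one.

Theorem 2 assumes nothing about computability, smoothness or the presence of linear utilities. With $1/\epsilon$ given in unary, as in [3], the two theorems form a dichotomy.

### 2.3 Applications

**Classical classes.** Gross substitutes have exponent $1$, by Lemma 2(b). Homothetic utilities, with or without a cap on utility, have exponent $2$, because their demand is a gradient and Lemma 2(c) applies.

**New classes.** No exponent can be dropped from the classification.

**Theorem 3.** For every $r\in[1,\infty]$ there is a utility function $u_r$ on two goods with $I(u_r)=\{r\}$.

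A family containing $u_r$ is therefore on the tractable side exactly when all its members have exponent $r$. So there is a continuum of maximal tractable classes.

**Covering constraints.** Consider an agent of [8] with delays $d_j$, constraint matrix $A$ and requirements $R_l$. Charge a fixed delay $L$ per unit of unmet requirement, which amounts to a free version of the default good discussed in [8]. Her utility is
$$u(x)=-\min_{0\le z\le x}\Big\{d\cdot z+L\sum_l\big(R_l-(Az)_l\big)^+\Big\}.\tag{1}$$
This function is concave and piecewise linear.

For any concave piecewise-linear utility and generic prices, demand traces a polygonal *expansion path* from the origin as income grows.

**Theorem 4.** Let $u$ be a concave piecewise-linear utility function. If all its generic expansion paths are straight, then $u$ is homothetic up to satiation and $2\in I(u)$. Otherwise $I(u)=\emptyset$.

So a family of such functions has an FPTAS if all its members are homothetic up to satiation, and is PPAD-hard otherwise.

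## 3 Algorithm under a Common Exponent

We prove Theorem 1. The algorithm does not need to know the common exponent $r$.

Normalize each supply, and the total budget, to $1$. For a large constant $C$, let $Q$ be $C/\epsilon$ times the input length. Put
$$\gamma=\epsilon/C,\qquad\kappa=\gamma/m,\qquad\rho=\gamma/Q.$$
Below, "poly" means polynomial in $Q$. Let $\sigma_i(y)\in\mathbb R^m$ be the smoothed share vector of agent $i$, with her offset included. Define
$$b(y)=\kappa\mathbf 1+\sum_iB_i\sigma_i(y),\qquad F(y)=\log b(y)-y.$$
A zero of $F$ clears the smoothed market after a small amount $\kappa$ of money is added to each good.

**Lemma 3.** For every $y$, the matrix $\nabla F(y)$ is invertible and $\|\nabla F(y)^{-1}\|_2\le2m/\kappa$.

*Proof.* The matrix $K=\operatorname{diag}b-\nabla b$ is $\kappa I$ plus a nonnegative combination of $r$-accretive matrices padded with zeros. That combination is $r$-accretive. Hence $\|Kv\|_r\ge\kappa\|v\|_r$, by Hölder's inequality if $1<r<\infty$ and by the triangle inequality otherwise. This gives $\|K^{-1}\|_2\le m/\kappa$. Finally, $\nabla F=-(\operatorname{diag}b)^{-1}K$ and $b_j\le2$. ∎

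Let $\Phi=\|F\|_2^2$, so that $\Phi(0)\le m\log^2(1/\kappa)$. The first and second partial derivatives of each $\sigma_i$ are $O(\rho^{-2})$, and $b_j\ge\kappa$. So within distance $1$ of the set $\{\Phi\le\Phi(0)\}$, the second partial derivatives of $\Phi$ are bounded by some $H=\mathrm{poly}\ge1$. Put
$$g=\kappa\gamma/m^2,\qquad h=g/H,\qquad\Delta=g^2/(2H).$$

> **Algorithm 1.**
> 1. Set $y=0$.
> 2. Estimate $\Phi$, to within $\Delta/8$, at $y$ and at its $2m$ neighbors $y\pm h\mathbf e_j$.
> 3. If a neighbor's estimate is smaller by at least $\Delta/2$, move there and return to step 2.
> 4. Output a rational approximation of $p=e^y$. Give each agent the average of the bundles sampled for her at $y$.

**Estimates.** To estimate $\sigma_i(y)$, draw offsets $\xi$, query the oracle at rational approximations of $e^{y+\zeta_i+\xi}$, and average the resulting share vectors. Each of these lies within $O(\eta)$ of $S_{2\eta}(y+\zeta_i+\xi)$. By Lemma 1, a suitable $\eta=1/\mathrm{poly}$ makes the bias smaller than any prescribed inverse polynomial.

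By Hoeffding's inequality, polynomially many samples make all estimates accurate with high probability. Also, since $\rho=\gamma/Q$, with high probability every sampled offset has $\|\xi\|_\infty\le\gamma$.

For bounded arity, replace sampling by a grid of mesh $\eta$ on $[-\gamma,\gamma]^k$ with Gaussian weights. Lemma 1 again bounds the error.

**Termination.** Each move lowers $\Phi$ by at least $\Delta/4$, so there are polynomially many moves.

Suppose $\|F(y)\|_2>\gamma$. By Lemma 3, $\|\nabla\Phi\|_2\ge\kappa\gamma/m$, so some partial derivative of $\Phi$ has magnitude at least $g$. Then some neighbor lowers $\Phi$ by at least $\Delta$, and the algorithm moves. Hence at termination $b_j=(1\pm O(\gamma))p_j$ for every $j$.

**Correctness.** Each sampled bundle dominates a bundle demanded at prices within a factor $e^{2\gamma}$ of $p$. Its utility is therefore at least $V_i(p,e^{-2\gamma}B_i)$, and its cost at $p$ is at most $E_i(p)+O(\gamma)B_i$. By quasi-concavity the average has the same two properties. This is condition 1.

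The total spending on good $j$ is
$$(1\pm O(\gamma))(b_j-\kappa)\pm\gamma\kappa.$$
This is at most $(1+O(\gamma))p_j$, which is condition 2. Summing over $j$ shows that $\sum_jp_j$ exceeds total spending by at most $m\kappa+O(\gamma)=O(\gamma)$, which is condition 3. ∎

## 4 Hardness without a Common Exponent

Assume that $\bigcap_u I(u)=\emptyset$. By Lemma 2(a), compactness and Helly's theorem on the line, at most two of the intervals already have empty intersection. Keep only those functions and the single-minded one. The building blocks below depend only on these functions, so they are constants of the reduction.

### 4.1 Networks

Many small agents with different offsets can imitate smoothed shares. We therefore work first with smooth markets.

A *smooth type* is a locally uniform limit of translates of one function $\sigma_{u,\rho}$. This includes the translates themselves. The function $\sigma_{u,\rho}$ extends to an entire function that is bounded wherever the imaginary part of its argument is bounded. By Montel's theorem, smooth types are real analytic with bounded derivatives. Moreover, every sequence of translates of a smooth type has a subsequence that converges to a smooth type, locally uniformly with all derivatives.

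A *network* consists of finitely many nodes, a constant $\lambda_j\ge0$ for each node, and finitely many *terms*. A term has a weight $w>0$, a smooth type $\sigma$, and an injective assignment of some coordinates of $\sigma$ to nodes. Its other coordinates are *frozen* at $0$.

Given log-prices $y$ on the nodes, a term spends $w\sigma_l$ at the node assigned to coordinate $l$. Let $b_j(y)$ be $\lambda_j$ plus all spending at node $j$, and put
$$K(y)=\operatorname{diag}b(y)-\nabla b(y).$$
By translating types, we can move any point $y$ to $0$, and we can freeze a node at any value. In particular, each principal submatrix of $K(y)$ is the matrix at $0$ of a smaller network.

Given supplies $c_j$, the *excess supply* at node $j$ is
$$Z_j(y)=c_j-e^{-y_j}b_j(y),\qquad\text{and}\qquad\nabla Z=\operatorname{diag}(e^{-y})K.$$

A *component* is a network whose nodes are divided into *ports* and *interior nodes*, subject to two conditions. Each interior node has $\lambda_j>0$ and supply $c_j=b_j(0)$. The interior block of $K(y)$ is nonsingular for every $y$.

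For fixed port values $v$, the map $(\log b_j-y_j)_j$ on the interior nodes is a local diffeomorphism. It is proper because $\log b_j$ is bounded. By Hadamard's global inverse theorem, the interior equations $Z_j=0$ have a unique solution. This solution is analytic in $v$ and vanishes at $v=0$.

Let $X(v)$ be the resulting vector of demands $e^{-y_j}b_j$ at the ports. Then
$$-\nabla X(v)=\operatorname{diag}(e^{-v})\cdot\big(\text{the Schur complement of the interior block of }K\big).\tag{2}$$
Components can be joined at their ports, which adds their demands. They can also be scaled, by multiplying all weights, constants and supplies by one positive number.

### 4.2 Building blocks

The first lemma turns the separate failures at all exponents into one unstable network.

**Lemma 4.** Some network has $\det K(0)<0$.

Damping a smallest such network by exactly the critical amount gives the next component. Its demand is monotone everywhere, but its first two derivatives vanish at one point.

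**Lemma 5.** There is a one-port component, with a positive constant at the port, for which $\varphi(v)=X(0)-X(v)$ is strictly increasing and
$$\varphi(v)=av^d+O(v^{d+1}),\qquad a>0,\quad d\ge3\text{ odd}.$$

Price effects generally act in both directions. The failures at $r=1$ and $r=2$ let us cancel one direction.

**Lemma 6.** For either sign, there is a two-port component for which $-\nabla X(0)$ has $(1,2)$ entry $0$ and $(2,1)$ entry $\pm1$. We call it a *coupler*.

### 4.3 The reduction

We reduce from the following problem.

**Lemma 7.** For each odd $d\ge3$ there is $\delta_0>0$ such that it is PPAD-hard to find $z$ with
$$|z_w^d-\ell_w(z)|\le\delta_0\quad\text{for all }w.$$
Here each $\ell_w$ has one of the forms $z_v$, $z_v\pm\frac12$ or $-z_v-z_{v'}-1$, with $v,v',w$ distinct. Each variable occurs in at most two of the forms.

The last lemma returns from networks to markets.

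**Lemma 8.** Consider networks with all $\lambda_j>0$ in which each node meets boundedly many terms. Suppose their weights, types, constants and positive supplies come from a fixed finite list. For every $\delta>0$ there are $\epsilon_0>0$ and a polynomial time map from these networks to markets over $\mathcal U$ with the following properties. Each node is a good, and the market has an exact equilibrium. In every $(\epsilon_0/n)$-equilibrium and every tight $\epsilon_0$-equilibrium, $|Z_j(\log p)|\le\delta$ at every node.

*Proof of Theorem 2.* Take $a$ and $d$ from Lemma 5, and take an instance of Lemma 7. Write
$$\ell_w(z)=\sum_vA_{wv}z_v+h_w.$$
Let $\alpha>0$ be a small constant, and put $\tau=a\alpha^{d-1}$.

Create a node for each variable $w$, and make it the port of its own copy of the component of Lemma 5. Let $c^0$ be that component's demand at $0$. For each $A_{wv}\ne0$, attach a coupler of sign $-A_{wv}$, scaled by $\tau$, with port 1 at $v$ and port 2 at $w$.

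Let $\tau Y_w(y)$ be the total demand of the couplers at $w$, and let $\Lambda_w=-\partial Y_w/\partial y_w(0)$. Decrease the constant at $w$ by $\tau\Lambda_w$, and give $w$ the supply
$$c^0+\tau\big(Y_w(0)-\Lambda_w-\alpha h_w\big).$$
For small $\alpha$, all constants and supplies are positive.

When the interior nodes clear, the excess supply at $w$ is
$$\varphi(y_w)+\tau\Big[Y_w(0)-Y_w(y)-\Lambda_w(1-e^{-y_w})-\alpha h_w\Big].$$
Let $\mu=\max_w|y_w|$. The choice of $\Lambda_w$ cancels the linear term in $y_w$ inside the bracket. By Lemma 6, on a bounded range of $y$ the excess supply is therefore
$$\varphi(y_w)-\tau\Big[\sum_vA_{wv}y_v+\alpha h_w+O(\mu^2)\Big].\tag{3}$$
The implied constants depend neither on the instance nor on $\alpha$.

Now suppose that $|Z_j(y)|\le\delta$ at every node, with $\delta$ small in terms of $\alpha$. At each node, $b_j/c_j$ lies between two positive constants independent of $\alpha$. So all $y_j$ lie in a fixed interval $[-R,R]$.

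By uniqueness and compactness, the interior values approach their exact solutions as $\delta\to0$, uniformly over the port values. Choose $\delta$ so small that (3) has absolute value at most $\alpha^{d+1}$.

On $[-R,R]$ we have $|\varphi(v)|\ge a'|v|^d$ for a constant $a'>0$. At a node attaining $\mu$, (3) gives
$$a'\mu^d\le O\big(\alpha^{d-1}(\mu+\alpha)\big).$$
Hence $\mu=O(\alpha)$. Put $z_w=y_w/\alpha$ and divide (3) by $a\alpha^d$. We obtain
$$z_w^d=\ell_w(z)+O(\alpha).$$

Fix $\alpha$ so that this error is at most $\delta_0/2$, and then fix $\delta$. The networks now satisfy the hypotheses of Lemma 8. Any approximate equilibrium of the resulting market yields a solution of the instance. ∎

## 5 Examples

**Every exponent occurs.** We prove Theorem 3. Consider an agent with budget $1$ who spends
$$\frac1{2r}+\frac12\min(p_2,1)$$
on good 2, and the rest on good 1. This is the demand of
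$$u_1=\min(x_2,1)+x_1(x_2-1)^+,\qquad u_\infty=x_1\min(x_2,\tfrac12),$$
and, for $1<r<\infty$, of $u_r=x_1f(x_2)$. Here $f(0)=0$, $f>0$ elsewhere, and
$$\frac{f'(x)}{f(x)}=\begin{cases}\dfrac{r+1}{(r-1)x}&x\le\dfrac{r+1}{2r},\\[2mm]\dfrac1{(2r-1)x-r}&x\ge\dfrac{r+1}{2r}.\end{cases}$$
The right side is continuous and decreasing, so $u_r$ is log-concave. The first-order condition $p_2/(1-p_2x)=f'(x)/f(x)$ gives the stated spending.

For $p_2>1$ the matrix of price effects is diagonal and nonnegative. For $p_2<1$ it is
$$\frac12\begin{pmatrix}2-1/r-p_2&p_2\\0&1/r\end{pmatrix}.$$
This is a convex combination of a nonnegative diagonal matrix, at $p_2=0$, and its limit at $p_2=1$. So $q\in I(u_r)$ exactly when that limit is $q$-accretive.

For $q=1$ this means $r=1$, and for $q=\infty$ it means $r=\infty$. For $1<q<\infty$ it means
$$(1-1/r)t^q-t^{q-1}+1/r\ge0\quad\text{for all }t>0.$$
The left side vanishes at $t=1$, where its derivative is $1-q/r$. So $q=r$ is necessary. It is sufficient by Young's inequality. ∎

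**Two tractable types that are hard together.** The Leontief utility $\min(x_1,x_2)$ has matrix $ss^{\mathsf T}$, where $s$ is its share vector. Its only exponent is $2$. The only exponent of $u_\infty$ is $\infty$.

Here Lemma 4 needs just two nodes. Combine a Leontief agent of weight $1$ with a $u_\infty$ agent of weight $2$ whose normalized price $p_2$ is just below $1$. Up to an arbitrarily small error,
$$K=\begin{pmatrix}1+s_1^2&1+s_1s_2\\s_1s_2&s_2^2\end{pmatrix},\qquad\det K=s_2(s_2-s_1).$$
The determinant is negative when $s_1>s_2$.

**A job with two slots.** In (1), take one unit of requirement and two slots with delays $d_1<d_2<L$. If slot 1 is expensive enough, the agent first fills her requirement from slot 2, and then spends additional income on moving to slot 1. Her expansion path bends.

By Theorems 2 and 4, this one type, together with single-minded agents, is PPAD-hard when slots and units may vary among agents. The scheduling algorithm of [8] thus depends on structure shared across the agents. If $d_1=d_2$, the paths are straight and the type is tractable.

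## A Related work on computation of market equilibrium

**Algorithms.** The closest earlier positive results are those for gross substitutes [5] and for monotone demand in Fisher markets [6]. Convex programs cover homothetic utilities [9, 12] and capped linear utilities [2]. Several of these algorithms depend polynomially on $\log(1/\epsilon)$, and Theorem 1 does not improve them on their own classes. We do not know whether that dependence is possible for every exponent.

**Hardness.** The closest general result is that of Chen, Paparas and Yannakakis [3], strengthened to constant error by Rubinstein [16]. It concerns exchange markets. The idea of using a non-monotone submarket as an amplifier comes from [3], where linear traders keep prices in a small range. Lemma 5 removes our need for such traders.

For Fisher markets, earlier reductions treat particular classes. These include separable piecewise-linear utilities [4, 17, 18] and Hylland–Zeckhauser markets, for which see [20, 21]. Our constant-error statement uses the fact that bundles contain only listed goods. Compare [19], which ties constant-error hardness with approximately optimal bundles to a PCP theorem for PPAD.

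**Stability and uniqueness.** Diagonal dominance is a classical condition in general equilibrium theory [1, 14]. The connection between principal minors and global invertibility is due to Gale and Nikaido [11]. The sign-reversal argument that ends the proof of Lemma 4 is due to Fiedler and Pták [10]. Lemma 1 is a quantitative form of the generic uniqueness of demand [13].

## B Missing Proofs of Section 2

We use the following form of revealed preference.

**(W)** If $x\in D(p)$ and $x'\in D(p')$, then $p'\cdot x<p\cdot x$ and $p\cdot x'<p'\cdot x'$ cannot both hold.

Indeed, the first inequality makes the agent strictly better off at $p'$. Either she obtains more utility, or she is satiated and pays less. The second inequality says the opposite.

Also, $E(e^y)$ is 1-Lipschitz in $\|y\|_\infty$, because $\log E(e^y)$ is 1-Lipschitz and $E\le1$.

**Proof of Lemma 1.** We may assume $\eta\le\delta^2/1024$. Say that a direction $z$ *splits* $y$ if $S_\eta(y)$ contains $s,s'$ with $z\cdot s\ge\delta/4$ and $z\cdot s'\le-\delta/4$.

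Suppose that $s,s'\in S_\eta(y)$ and $s_j-s'_j>\delta$. Their coordinate sums differ by at most $2\eta$. Choose a multiple $t\in[0,1]$ of $\delta/8$ such that $t\sum_ls_l$ is within $\delta/8$ of $(s_j+s'_j)/2$. Then $z=\mathbf e_j-t\mathbf 1$ splits $y$. There are $O(k/\delta)$ such directions, and each has $\|z\|_\infty\le1$.

Put $\tau_1=32\eta/\delta$ and $\tau_2=\delta/32$. We claim that $z$ cannot split both $y$ and $y+\tau z$ when $\tau_1\le\tau\le\tau_2$.

Otherwise, take $s'\in S(y')$ with $y'$ within $\eta$ of $y$ and $z\cdot s'\le-\delta/4$. Take $s\in S(y'')$ with $y''$ within $\eta$ of $y+\tau z$ and $z\cdot s\ge\delta/4$. Let $\Delta=y''-y'$, so that $\|\Delta\|_\infty\le2\tau$. Moving from $y'$ to $y''$ changes the cost of the bundle with shares $s'$ by
$$\sum_ls'_l(e^{\Delta_l}-1)\le-\tau\delta/4+2\eta+4\tau^2<0.$$
Symmetrically, the bundle with shares $s$ is cheaper at $y'$ than at $y''$. This contradicts (W).

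So on a line in direction $z$, the split points within each parameter interval of length $\tau_2$ have measure at most $\tau_1$. Conditioned on the line, the parameter is Gaussian with standard deviation at least $\rho/\sqrt k$. The probability of being split by $z$ is therefore $O(\tau_1/\tau_2+\tau_1\sqrt k/\rho)$. Summing over the directions proves the lemma. ∎

**Proof of Lemma 2.**

(a) By the Lumer–Phillips theorem, $M$ is $r$-accretive exactly when $\|e^{-tM}\|_{r\to r}\le1$ for all $t\ge0$. This norm is continuous in $r\in[1,\infty]$. It is log-convex in $1/r$ by the Riesz–Thorin theorem, since a real matrix has the same norm on real and complex $\ell_r$. So each matrix defines a closed interval, and $I(u)$ is the intersection of these intervals.

(b) Raising $y_l$ by $t>0$ increases $E$ by at most $s_l(e^t-1)$. To see this, note that a satiated agent can keep her bundle, while an unsatiated agent already has $E=1$. Hence $\partial E/\partial y_l\le s_l$ almost everywhere.

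The $l$-th column sum of $M_{u,\rho}$ is the Gaussian average of $s_l-\partial E/\partial y_l$, so it is nonnegative. With nonpositive off-diagonal entries, this is 1-accretivity.

(c) All smoothings of the bounded field $s$ are curl-free. So $s$ is almost everywhere the gradient of a Lipschitz function of $y$. Regard this function as a function $\Psi$ of $p$. Almost everywhere, $\nabla\Psi$ is the demand and $p\cdot\nabla\Psi=E$. We show that $\Psi$ is concave.

Suppose first that $u$ has no maximizer. Then $\Psi(tp)=\Psi(p)+\log t$. By (W), along almost every line in a given direction, the derivative of $\Psi$ cannot pass from negative to positive. By continuity, $\Psi$ is quasi-concave. Thus $e^\Psi$ is positive, quasi-concave and homogeneous of degree one. Such a function is concave, and then so is $\Psi$.

Now suppose that $u$ has a maximizer. Let $\chi(t)=t$ for $t\le1$ and $\chi(t)=1+\log t$ for $t\ge1$. The function $\chi(\Gamma(p))$ is concave and has the same radial derivative as $\Psi$. So their difference is constant on rays. On the open set $\{\Gamma<1\}$, which meets every ray, demand equals $\nabla\Gamma$ almost everywhere, so the difference is locally constant there. It is therefore constant, and $\Psi$ is concave.

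Finally, $\mathbb E\,\Psi(p\circ e^\xi)$ is concave, and its Hessian is
$$-\operatorname{diag}(p)^{-1}M_{u,\rho}\operatorname{diag}(p)^{-1}.$$
Hence $M_{u,\rho}$ is positive semidefinite. ∎

## C Missing Proofs and Details of Section 4

**Proof of Lemma 4.** A *test* is a pair $(M,v)$, where $M$ is some $M_{u,\rho}(y)$ and $v\ne0$ is a vector whose nonzero entries have distinct absolute values. For $v_j\neq0$ put $\pi_j=\operatorname{sgn}(v_j)(Mv)_j$. Define
$$g(\beta)=\frac{\sum_j|v_j|^\beta\pi_j}{\sum_j|v_j|^\beta},$$
with both sums over the support of $v$. This function extends continuously to $\beta\in[-\infty,\infty]$. It is also jointly continuous in $\beta$ and the nonzero entries of $v$.

*Step 1: every $\beta$ has a test with $g(\beta)<0$.*

- For $0<\beta<\infty$, use a violation at $r=\beta+1$, and perturb $v$ to separate its absolute values.
- For $\beta=\infty$, take a row with $M_{ll}<\sum_{j\ne l}|M_{lj}|$. Put $v_l=1$ and $v_j=-(1-\eta_j)\operatorname{sgn}M_{lj}$, with small distinct $\eta_j>0$. Then $g(\infty)=\pi_l<0$.
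- For $-\infty\le\beta\le0$, take a column with $M_{ll}<\sum_{j\ne l}|M_{jl}|$. Put $v_l=1$ and $v_j=-\eta_j\operatorname{sgn}M_{jl}$, with small distinct $\eta_j>0$. Then $\pi_j<0$ for all $j\ne l$ in the support, and $\sum_j\pi_j<0$. For $\beta\le0$ these coordinates have at least the weight of coordinate $l$, so $g(\beta)<0$.

By compactness, finitely many tests $(M^i,v^i)$ satisfy $\min_ig_i(\beta)<0$ for all $\beta$. This persists under small perturbations of the nonzero entries. After perturbing and rescaling, we may assume that each nonzero $|v^i_j|$ equals $\theta^{n_{ij}}$, for one common $\theta>1$. Here the $n_{ij}$ are distinct integers for each $i$, with minimum $0$ and maximum $d_i$.

*Step 2: combining the tests.* Define the binary forms
$$G_i(a,b)=\sum_j\pi_{ij}\,a^{n_{ij}}b^{d_i-n_{ij}}.$$
On the segment $a,b\ge0$, $a+b=1$, the sign of $G_i$ is that of $g_i(\beta)$, where $a/b=\theta^\beta$. This includes the endpoints. Hence
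$$\sum_i\max(-G_i,0)\,G_i<0$$
throughout the segment.

Approximate each $\max(-G_i,0)$ uniformly by a polynomial $W_i$ that is positive on the segment. Then $\sum_iW_iG_i<0$ there. Using powers of $a+b$, make $W_i$ homogeneous of degree $T-d_i$, for a common $T$.

Pólya's theorem [15] states that if a form is positive on this segment, then its product with every sufficiently high power of $a+b$ has all coefficients positive. Apply it to each $W_i$ and to $-\sum_iW_iG_i$. After increasing $T$, each $W_i$ has positive coefficients, and all $T+1$ coefficients of $\sum_iW_iG_i$ are negative.

*Step 3: the network.* Create nodes $(q,\pm)$ for $0\le q\le T$, with zero constants. Define the vector $z$ by $z_{(q,\pm)}=\pm\theta^q$.

For each $i$, each monomial $w\,a^tb^{T-d_i-t}$ of $W_i$, and each sign $\varsigma$, create a term of weight $w\theta^{-t}$ whose type has matrix $M^i$ at $0$. Assign its coordinate $j$ to the node
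$$(t+n_{ij},\ \varsigma\operatorname{sgn}v^i_j),$$
and freeze the coordinates with $v^i_j=0$.

On this term's coordinates, $z$ equals $\varsigma\theta^tv^i$. So at the node of coordinate $j$, the term contributes $w\pi_{ij}$ to $\operatorname{sgn}(z)\circ K(0)z$. Summing over the terms, the entry of $\operatorname{sgn}(z)\circ K(0)z$ at $(q,\pm)$ is the coefficient of $a^qb^{T-q}$ in $\sum_iW_iG_i$. This coefficient is negative.

Therefore $(K(0)+\Lambda)z=0$ for a positive diagonal matrix $\Lambda$. If all principal minors of $K(0)$ were nonnegative, expansion in principal minors would give $\det(K(0)+\Lambda)\ge\det\Lambda>0$. So some principal minor is negative. Freeze the nodes outside it. ∎

**Proof of Lemma 5.** Choose a network with $\det K(0)<0$ and with the least possible number $N$ of nodes. By minimality, all proper principal minors of $K(y)$ are nonnegative at every $y$. Put
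$$\lambda^*=\sup\{\lambda:\det(K(y)+\lambda I)\le0\text{ for some }y\}.$$
This is positive because $\det K(0)<0$, and finite because $K$ is bounded.

Choose pairs $(y^t,\lambda^t)$ as in this definition with $\lambda^t\to\lambda^*$. Translate the network by $y^t$, and pass to a subsequence along which all its types converge. In the limiting network, proper principal minors are still nonnegative. Moreover, $\det(K(y)+\lambda^*I)\ge0$ for all $y$, with equality at $y=0$.

Add $\lambda^*$ to every constant, and let $K$ now denote the new matrix. Make node 1 the port. The interior block has determinant at least $(\lambda^*)^{N-1}$, so this is a component. By (2),
$$\varphi'(v)=e^{-v}\,\frac{\det K}{\det K_{\mathrm{interior}}}\ge0,\qquad\varphi'(0)=0.$$

Spending is bounded, so $X(v)\to0$ as $v\to\infty$, while $X(0)>0$. Thus $\varphi$ is analytic, nondecreasing and non-constant. It is therefore strictly increasing, and its first nonzero Taylor term at $0$ has a positive coefficient and odd degree. That degree is not $1$. ∎

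**Proof of Lemma 6.** Let $\mathcal C\subseteq\mathbb R^2$ be the set of off-diagonal pairs of $-\nabla X(0)$, over all two-port components. It is a convex cone, and it is closed under swapping the two coordinates. Using a single term, it contains every pair $(M_{jl},M_{lj})$ with $j\ne l$ and $M=M_{u,\rho}(y)$. Call these pairs *direct*.

Let $(a,a')$ and $(b,b')$ be direct. Connect the corresponding terms in series through one interior node. Give that node a constant so large that its diagonal entry of $K$ is always positive. By (2), a positive multiple of $(-ab,-a'b')$ belongs to $\mathcal C$.

Since $1$ is not a common exponent, Lemma 2(b) gives a direct pair $(a,a')$ with $a>0$. Connecting it in series with itself, and adding the swapped result, gives $(-1,-1)\in\mathcal C$.

We also have $(1,1)\in\mathcal C$. If $a'\ge0$, add $(a,a')$ to its swap. If $a'<0$, connect $(a,a')$ in series with $(a',a)$.

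Since $2$ is not a common exponent, Lemma 2(c) gives a direct pair with unequal entries. This pair, its swap and $\pm(1,1)$ generate $\mathbb R^2$ as a cone. ∎

**Proof of Lemma 7.** We use the PPAD-completeness of Pure-Circuit [7]. In that problem every node is the output of exactly one gate, and one seeks values in $\{0,1,\bot\}$ satisfying all gates. There are two kinds of gate.

- A NOR gate has two inputs. It outputs $1$ if both are $0$, and outputs $0$ if either is $1$.
- A PURIFY gate has one input and two outputs. At least one output lies in $\{0,1\}$. If the input lies in $\{0,1\}$, both outputs equal it.

By copying values through trees of PURIFY gates, we may assume that each node is an input to at most one gate.

For each node $w$, introduce variables $z_{w'},z_{w''},z_w$ with target equations
$$z_{w'}^d=t_w,\qquad z_{w''}^d=z_{w'},\qquad z_w^d=z_{w''}.$$
For the output of a NOR gate, put $t_w=-z_v-z_{v'}-1$. For the two outputs of a PURIFY gate, put $t_w=z_v+\frac12$ and $t_w=z_v-\frac12$.

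In an approximate solution with $\delta_0\le1$, the largest absolute value $\mu$ satisfies $\mu^d\le2\mu+2$. So $\mu<2$ and $|t_w|\le5$. For small $\delta_0$, uniform continuity puts $z_w$ within $0.03$ of the real $d^3$-th root of $t_w$.

We have $0.4^{1/27}>0.96$ and $5^{1/27}<1.07$. Hence $|z_w|\le1.1$ always. If $|t_w|\ge0.4$, then $z_w$ has the sign of $t_w$ and $|z_w|\ge0.9$.

Read $z_w\ge0.9$ as $1$, read $z_w\le-0.9$ as $0$, and read anything else as $\bot$. For a NOR gate, two zeros give $t_w\ge0.8$, and a one gives $t_w\le-0.8$. For a PURIFY gate, one output always has $|t_w|\ge\frac12$. If the input is $0$ or $1$, both outputs have $|t_w|\ge0.4$ with the correct sign. So all gates are satisfied. ∎

**Proof of Lemma 8.** Make each node a good, with a single-minded agent of budget $\lambda_j$. For each frozen coordinate of each term, create a fresh good. Give it supply $P$ and a single-minded agent of budget $P$, where $P$ is a large constant. Each term of weight $w$ will be replaced by agents of total budget about $w$.

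*Prices are bounded.* In a tight $\epsilon$-equilibrium with small $\epsilon$, the spending on each node lies between two fixed positive constants. So its price lies in a fixed compact subset of $(0,\infty)$. Each frozen good has price $1+O(1/P+\epsilon)$. These bounds do not depend on how the terms are replaced.

*Replacing a term.* On the relevant compact range, approximate its type by $\sigma_{u,\rho}(\cdot+\zeta)$. Take a large cube carrying almost all the Gaussian mass, and partition it into cubes of side $\eta$. For each small cube, create an agent with function $u$. Her budget is $w$ times the mass of the cube, and her offset is $\zeta$ plus a point of the cube.

Whichever optimal bundles these agents choose, their total spending differs from $w\sigma_{u,\rho}(y+\zeta)$, in each coordinate, by at most $w$ times
$$\text{the omitted mass}\;+\;\mathbb E\operatorname{diam}_\infty S_\eta(y+\zeta+\xi).$$
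By Lemma 1 this can be made arbitrarily small, uniformly in $y$. The points can be chosen so that the exponentials of the offsets are rational. Budgets and supplies can be rounded to rationals with arbitrarily small further error.

Fix these choices. As $\epsilon\to0$, bundles satisfying condition 1 of Definition 1 approach the graph of demand, uniformly on compact price ranges. This follows from the continuity of $V$ and $E$. Only finitely many kinds of agent occur, and each good is listed by boundedly many agents. So for a sufficiently small constant $\epsilon_1$, every tight $\epsilon_1$-equilibrium has $|Z_j|\le\delta$ at every node.

*The other notion of approximation.* In an $\epsilon$-equilibrium, let $T_j$ be the spending on good $j$. The total budget is $O(n)$, so conditions 1 and 3 give
$$\sum_jp_jc_j=O(n),\qquad\sum_j(p_jc_j-T_j)=O(\epsilon n).$$
By condition 2, each summand in the second sum is at least $-\epsilon p_jc_j$. So each is at most $O(\epsilon n)$. The single-minded agents bound every $p_jc_j$ below by a positive constant. Hence an $(\epsilon_0/n)$-equilibrium is a tight $O(\epsilon_0)$-equilibrium. Choose $\epsilon_0\le\epsilon_1$ accordingly.

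*Existence.* The correspondence $p\mapsto(T_j/c_j)_j$, with optimal bundles, maps a compact box of positive prices into itself. It has nonempty convex values and a closed graph. Kakutani's theorem gives an exact equilibrium. Rounding its prices, and rounding its bundles upward, gives approximate equilibria of polynomial bit length. ∎

## D Piecewise-Linear Utilities

We prove Theorem 4, using a standard fact of parametric linear programming. For price directions outside finitely many hyperplanes, demand is unique at every income. It follows the projection of a path of edges of the hypograph of $u$, and this path is the same for all nearby directions.

**Straight paths.** For an attained level $t>u(0)$, let $\Gamma_t(p)$ be the least cost of utility $t$. At generic $p$, the gradient $\nabla\Gamma_t(p)$ is the point of the expansion path at level $t$.

If the paths are straight, these gradients are parallel for different $t$. Since $p\cdot\nabla\Gamma_t=\Gamma_t$, the gradient of $\log\Gamma_t$ does not depend on $t$. So the functions $\Gamma_t$ are proportional, which means that $u$ is homothetic up to satiation.

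Demand is then almost everywhere the gradient of $\log\Gamma_t$ if $u$ has no maximizer. Otherwise it is the gradient of $\chi(\Gamma)$, with $\chi$ as in Appendix B. Lemma 2(c) gives $2\in I(u)$.

**Bent paths.** Suppose $r\in I(u)$. We show that no generic path bends.

Let $x$ lie in the relative interior of a segment of such a path, and let $z$ be the segment's direction. Then $x$ is demanded on a relatively open set $\mathcal P$ of prices with $p\cdot x=1$. Near these prices demand is smooth, with matrix of price effects
$$M=\mu s^{\mathsf T},\qquad s=p\circ x,\qquad\mu=\frac{p\circ z}{p\cdot z}.$$
This matrix is a limit of smoothed matrices, so it is $r$-accretive. The support of $\mu$ is contained in the support of $s$. If $x_j,x_l>0$ for distinct $j,l$, then $p_j/p_l$ is not constant on $\mathcal P$.

*Case $1<r<\infty$.* Accretivity says that
$$\Big(\sum_j\mu_j\operatorname{sgn}(v_j)|v_j|^{r-1}\Big)(s\cdot v)\ge0.$$
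The second factor changes sign across its zero set, so the first factor vanishes there. Taking $v=s_l\mathbf e_j-s_j\mathbf e_l$ gives
$$\mu_js_l^{r-1}=\mu_ls_j^{r-1}.$$
Thus $\mu$ is proportional to $(s_j^{r-1})_j$. If the support of $x$ contains two goods, varying $p_j/p_l$ forces $r=2$, and then $z$ is parallel to $x$. If the support is one good, $z$ is again parallel to $x$. So every segment lies on a line through the origin, and the path does not bend.

*Case $r=1$.* If two goods $j,l$ are in the support, their two column conditions force $\mu_j=\mu_l=\frac12$. This fixes $p_j/p_l$, which is impossible. So the support is always one good, and the path does not bend.

*Case $r=\infty$.* The row conditions give $s_j\ge\frac12$ whenever $\mu_j\ne0$. On the first segment $\mu=s$. Two goods in its support would both have share $\frac12$ throughout $\mathcal P$, which is impossible. So the first segment lies on one axis.

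Just after a first bend, every other good has share below $\frac12$, so its coordinate of $z$ is zero. The path therefore continues along the same axis, which contradicts the bend. ∎
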